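# Extendable diffeomorphisms of plane curves and an adjunction formula for families

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an adjunction formula for families of smoothly embedded surfaces in a symplectic 4-manifold. The proof treats the complements of the surfaces as a family of 4-manifolds with contact boundary. As a consequence, a mapping class of a smooth plane curve extends to a diffeomorphism of $\mathbb{CP}^2$ if and only if it is the monodromy of a loop of complex curves. We also give applications to surface bundles and to Maslov classes.

## 1. Introduction

Let $C$ be a closed, connected, oriented surface, smoothly embedded in a closed oriented 4-manifold $X$. Write $\operatorname{Mod}(C)$ for its mapping class group, and $\operatorname{Ext}(X,C)$ for the subgroup of classes induced by orientation-preserving diffeomorphisms of $X$. If $C\subset\mathbb{CP}^2$ is a smooth complex curve of degree $d$, write $\operatorname{Mon}(C)$ for the monodromy group of the family of all such curves. Isotopy extension gives
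$$\operatorname{Mon}(C)\subset \operatorname{Ext}(\mathbb{CP}^2,C)\subset \operatorname{Mod}(C).\tag{1.1}$$

The groups $\operatorname{Ext}(X,C)$ were computed for unknotted surfaces in $S^4$ by Montesinos [Mo83] and Hirose [Hi02]. Hirose [Hi05] then studied plane curves. He showed that every mapping class extends when $d=3,4$, and that the Rokhlin quadratic form is an obstruction when $d\ge5$ is odd. See also [HY08].

The smallest group in (1.1) is known. The isomorphism $T^*C\cong\mathcal O(d-3)|_C$ defines a $(d-3)$-spin structure $\phi_d$ on $C$. Salter [Sa19] and Calderon–Salter [CS21] proved that $\operatorname{Mon}(C)$ is its stabilizer. The middle group has remained undetermined.

**Question 1.1.** What is $\operatorname{Ext}(\mathbb{CP}^2,C)$ for $d\geq5$? Can a diffeomorphism of the pair move $\phi_d$?

To our knowledge, the Rokhlin form has been the only obstruction, so that for even $d$ no mapping class was known not to extend. There are two difficulties.

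- The structure $\phi_d$ is built from the complex structure along $C$, which a diffeomorphism need not respect.
- The obstructions to isotopy of surfaces from families gauge theory in [Ba20] and [IKMT, Section 4] concern surfaces that violate the adjunction inequality. A complex curve attains equality.

We address both by proving a family version of the equality case.

### 1.1. The adjunction formula for families

Let $(X,\omega)$ be a closed connected symplectic 4-manifold with canonical bundle $K$. Call a surface $C\subset X$ *sharp* if
$$C\cdot C>0,\qquad \langle[\omega],C\rangle\ge0,\qquad \langle c_1(X),C\rangle=\chi(C)+C\cdot C .$$
Symplectic surfaces of positive square are sharp, and so are oriented Lagrangian surfaces of genus at least two. A surface of either kind, with normal bundle $N$, has an *adjunction isomorphism* $TC\otimes N\cong K^{-1}|_C$, defined up to homotopy (Section 2).

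A *family of surfaces* over a compact connected manifold $B$ is a submanifold $E\subset B\times X$ that is a smooth bundle over $B$ with closed, connected, oriented fibers $C_b$. We regard its vertical tangent bundle $T$ and its normal bundle $N$ as complex line bundles.

**Theorem 1.2.** *For every family $E$ of sharp surfaces there is an isomorphism $T\otimes N\cong K^{-1}|_E$. In particular,*
$$c_1(X)|_E=e(T)+e(N)\quad\text{in }H^2(E;\mathbb Z).$$
*Given finitely many members of the family, each symplectic or Lagrangian, the isomorphism can be chosen to restrict to their adjunction isomorphisms.*

The family is only assumed to be smooth, and there is no condition on $b_1(X)$ or $b^+_2(X)$.

The method comes from Iida, Konno, Mukherjee and Taniguchi [IKMT]. To study isotopies that move the boundary, they set up the equations of Kronheimer–Mrowka [KM97] for families of 4-manifolds whose boundaries carry varying contact structures. The almost Kähler cones on these boundaries force all solutions towards a canonical one. The complements of the surfaces $C_b$ form such a family. We attach the cones, but close them up again at a large finite distance. The spinor of every solution is then nowhere zero on $C_b$, and this yields the isomorphism.

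### 1.2. Extendable mapping classes

Our main application answers Question 1.1.

**Theorem 1.3.** *Let $C\subset\mathbb{CP}^2$ be a smooth complex curve of degree $d\ge5$. Then*
$$\operatorname{Ext}(\mathbb{CP}^2,C)=\operatorname{Mon}(C)=\operatorname{Stab}(\phi_d).$$

For a sextic, for example, the extendable classes form a subgroup of index $3^{20}$. The upper bound holds in the following generality.

**Theorem 1.4.** *Let $(X,\omega)$ be a closed symplectic 4-manifold with $H_1(X;\mathbb Z)=0$, and let $C$ be a connected symplectic surface with $C\cdot C>0$. Suppose that $r\geq1$ divides $c_1(K)+PD[C]$. If a diffeomorphism of $X$ preserves $[\omega]$ and the oriented surface $C$, then it preserves the induced $r$-spin structure on $C$.*

**Remark 1.5.** For an ample curve in a simply connected projective surface we may take $[\omega]=PD[C]$. Thus $\operatorname{Ext}(X,C)$ equals the monodromy group of the linear system whenever the latter is the full stabilizer of the $r$-spin structure. This includes non-hyperelliptic ample curves of genus at least five in smooth toric surfaces [Sa19, CS21].

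Donaldson [Do00] asked which loops on a complex curve are vanishing cycles, and Salter [Sa19] answered this for plane curves in terms of $\phi_d$. The answer turns out to depend only on the smooth topology of the pair.

**Corollary 1.6.** *A non-separating simple closed curve on a smooth plane curve of degree $d\ge5$ is the vanishing cycle of a nodal degeneration if and only if its Dehn twist extends to a diffeomorphism of $\mathbb{CP}^2$.*

### 1.3. Surface bundles and Lagrangian surfaces

Families with more parameters constrain the Miller–Morita–Mumford classes $\kappa_i=\pi_!(e(T)^{i+1})$.

**Theorem 1.7.** *Suppose that $b_1(X)=0$, and let $\pi:E\to B$ be a family of sharp surfaces of positive genus. Then $\kappa_i=0$ in $H^{2i}(B;\mathbb Q)$ for all $i\ge1$. In particular, if $B$ is a closed oriented surface, then $E$ has signature zero.*

For families of complex plane curves, the vanishing of the signature is known from Kuno's work [Ku08]. Theorem 1.7 applies to any smooth family of surfaces in $\mathbb{CP}^2$ with the same homology class and genus.

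**Theorem 1.8.** *In a closed symplectic 4-manifold, every smooth isotopy between closed, connected, orientable Lagrangian surfaces of genus at least two preserves the Maslov class.*

**Remark 1.9.** Several ingredients are borrowed. Long cones closed by rescaled symplectic pieces appear in the excision theorem of Mrowka–Rollin [MR06]. Our metrics are given by Calabi's ansatz, and the deformation in Lemma 4.1 is symplectic inflation. Lemma 3.2 is due to Taubes [Ta94]. The passage to a solution on $\mathbb C^2$ in Section 5 follows the strategy of [Ta96].

*Organization:* Section 2 associates a line bundle to an embedded surface. Section 3 sets up the equations in families, and Section 4 constructs the metrics and perturbations. Section 5 contains the non-vanishing result for spinors. Theorems 1.2–1.4 are proved in Section 6, and Theorems 1.7 and 1.8 in Section 7. The appendix proves Taubes's lemma with the uniform constant that we need.

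## 2. The line bundle of an embedded surface

### 2.1. Adjunction isomorphisms

We follow the conventions of [KM07]. As in [IKMT], a $\mathrm{Spin}^c$ structure is defined without reference to a metric. Once a metric is chosen, it gives spinor bundles $S^\pm$ and a Clifford multiplication $\rho$.

A self-dual 2-form $\Omega$ of length $\sqrt2$ determines an almost complex structure. The $-2i$ and $+2i$ eigenspaces of $\rho(\Omega)$ give a splitting
$$S^+=\mathcal L(\Omega)\oplus\bigl(\mathcal L(\Omega)\otimes\Lambda^{0,2}\bigr),$$
and we write $\Phi=(\alpha,\beta)$ accordingly.

For an oriented surface $C$, let $\Omega_C$ be the sum of the area forms of $TC$ and $N$, and set $\mathcal L_C=\mathcal L(\Omega_C)$. Then
$$\det S^+|_C\cong\mathcal L_C^{2}\otimes TC\otimes N.\tag{2.1}$$
Since the space of metrics is contractible, the choice of metric is immaterial. In a family, these bundles form a line bundle $\mathcal L\to E$.

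From now on we use the canonical $\mathrm{Spin}^c$ structure $\mathfrak s$ of $\omega$, so that $\det S^+=K^{-1}$. By (2.1), $\mathcal L_C$ has degree zero when $C$ is sharp.

For a compatible metric, $\mathcal L(\omega)$ has a canonical unit section $\Phi_0$. Its orthogonal projection to $\mathcal L_C$ vanishes only where $\Omega_C=-\omega$. This never happens if $\omega|_C\geq0$. Such a surface therefore has a trivialization $t_\omega$ of $\mathcal L_C$, defined up to homotopy.

Substituting $t_\omega$ into (2.1) defines the *adjunction isomorphism*. For a complex curve it is $v\otimes n\mapsto v\wedge n$.

### 2.2. Higher spin structures

An *$r$-spin structure* on $C$ is a line bundle $\zeta$ with an isomorphism $\zeta^r\cong T^*C$, up to isomorphism and homotopy.

Suppose that $H_1(X;\mathbb Z)=0$. Then roots of line bundles on $X$ are unique when they exist, and isomorphisms between line bundles are unique up to homotopy. Let $C$ be symplectic, and let $L$ be the line bundle with a section cutting out $C$, so that $L|_C\cong N$. If $\zeta^r\cong K\otimes L$, the adjunction isomorphism gives
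$$\zeta^r|_C\cong K|_C\otimes N\cong T^*C .$$
This is the induced $r$-spin structure $\phi_r(\omega,C)$. It depends on $\omega$ only through $K$ and the homotopy class of the adjunction isomorphism. For a plane curve and $r=d-3$, it is the structure denoted $\phi_d$ in the introduction.

## 3. Seiberg–Witten equations for families

### 3.1. Notation

Fix the homology class of a sharp surface $C$, and set
$$\mathcal K=\{s[\omega]+t\,PD[C]\mid s,t\ge0,\ (s,t)\neq(0,0)\}.$$
This set is convex, and its elements have positive square.

A *datum* is a triple $\mathfrak a=(g,A_0,\Omega)$ consisting of a metric, a $\mathrm{Spin}^c$ connection on $\mathfrak s$, and a closed 2-form with $[\Omega]\in\mathcal K$. Describing $A_0$ by its determinant connection $A_0^t$, we see that the space of data is convex.

For $A=A_0+a$, with $a$ an imaginary 1-form, put
$$P=\rho(d^+a),\qquad \tau=(\Phi\Phi^*)_0,\qquad \tau_0=\rho(\tfrac i4\Omega^+),\qquad \mathcal R=\tfrac12\rho(F^+_{A_0^t})+\tfrac14\operatorname{scal}.$$
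The equations are
$$D_A\Phi=0,\qquad P=\tau-\tau_0 .\tag{3.1}$$
They have formal dimension zero. A reducible solution would give a closed anti-self-dual representative of $[\Omega]$, so there are none.

### 3.2. The energy identity

For Hermitian endomorphisms we write $|P|^2=\operatorname{tr}P^2$.

**Lemma 3.1.** *Every pair $(a,\Phi)$ satisfies*
$$\int_X|D_A\Phi|^2+\tfrac12|P-\tau+\tau_0|^2=\int_X|\nabla_A\Phi|^2+\langle\mathcal R\Phi,\Phi\rangle+\tfrac12|P|^2+\tfrac12|\tau-\tau_0|^2.\tag{3.2}$$
*Wherever $\Omega$ is self-dual of length $\sqrt2$, we have*
$$|\tau-\tau_0|^2=\tfrac12(1-|\Phi|^2)^2+2|\beta|^2.\tag{3.3}$$

*Proof.* The Weitzenböck formula reads $D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R+P$, and $\langle P\Phi,\Phi\rangle=\operatorname{tr}(P\tau)$. Moreover $\int\operatorname{tr}(P\tau_0)$ is a multiple of $\int da\wedge\Omega=0$. Expanding the square gives (3.2).

Where $\Omega$ is self-dual of length $\sqrt2$, we have $\tau_0=\operatorname{diag}(\frac12,-\frac12)$. Hence
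$$|\tau-\tau_0|^2=\tfrac12(|\alpha|^2-|\beta|^2-1)^2+2|\alpha|^2|\beta|^2,$$
which equals (3.3). ∎

A *Taubes datum* is a datum with $(g,\Omega)$ almost Kähler, together with a unit section $\Phi_0$ of $\mathcal L(\Omega)$, such that $D_{A_0}\Phi_0=0$ and
$$8|\nabla_{A_0}\Phi_0|^2+|\mathcal R|\le\tfrac12\tag{3.4}$$
everywhere. Multiplying $g$ and $\Omega$ by $k$ divides the left side of (3.4) by $k$. So a compact family of almost Kähler structures, with their canonical spinors and connections, gives Taubes data after rescaling.

**Lemma 3.2** (Taubes). *For a Taubes datum, the moduli space of (3.1) is the single regular point $[A_0,\Phi_0]$.*

The proof is in Appendix A.

### 3.3. A class defined by the parametrized moduli space

Let $B$ be a compact connected manifold, possibly with corners, and let $B_0$ be a closed subcomplex. Consider a smooth family of data over $B$ that is a family of Taubes data over $B_0$. By Lemma 3.2 and compactness, the moduli space is a single regular point over a neighborhood of $B_0$.

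Add to (3.1) a small generic self-dual perturbation that vanishes near $B_0$. As usual [Ru98, LL01], the parametrized moduli space is a compact manifold $\mathcal M$ of dimension $\dim B$. A homology orientation of $X$ orients the map $p:\mathcal M\to B$. Let $m$ be its degree. If $B_0\neq\emptyset$, then $m=\pm1$.

The gauge group acts freely on solutions. Hence there is a universal line bundle $\mathbb U\to\mathcal M\times X$ such that the spinors form a section of $S^+\otimes\mathbb U$. Over $B_0$, the representatives $(A_0,\Phi_0)$ trivialize $\mathbb U$. Pushing forward its relative Chern class gives
$$u=(p\times\mathrm{id})_!\,c_1(\mathbb U)\in H^2(B\times X,\,B_0\times X;\mathbb Z).\tag{3.5}$$
Both $m$ and $u$ are compatible with restriction to a boundary face of $B$.

## 4. Construction of conical families

### 4.1. A cone with a cap

Let $n=C\cdot C>0$. Choose a metric $g_C$ on $C$ with area form $\mu$ and total area $2\pi n$. Choose a unitary connection on $N$ with curvature $-i\mu$, and write its connection form on the unit circle bundle $Y$ as $-i\theta$. Then $d\theta=\mu$, so $\theta$ is a contact form.

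Fix a smooth function $\varphi$ on $(0,1]$ that is positive on $(0,1)$, equals $2x$ on $(0,\frac13]$, and equals $2(1-x)$ on $[\frac23,1]$. Set $\varphi_R(x)=R\varphi(x/R)$. On $(0,R)\times Y$ define
$$\Omega=d(x\theta),\qquad g_R=\varphi_R^{-1}dx^2+\varphi_R\,\theta^2+x\,g_C .\tag{4.1}$$
This structure is Kähler. Indeed, its $(1,0)$-forms are generated by those of $C$ and by $\varphi_R^{-1}dx+i\theta$, whose differential $i\mu$ has type $(1,1)$.

For $x\le R/3$, the substitution $x=s^2/2$ identifies (4.1) with the cone on $(Y,\theta)$ used in [KM97, IKMT]. Near $x=R$, the function $\sqrt{2(R-x)}$ is a radial coordinate on $N$, and (4.1) extends smoothly over the zero section $C=\{x=R\}$. Thus for $R>3x_0>0$,
$$Z_R=\{x_0\le x\le R\}$$
is a Kähler disk bundle over $C$ whose structure near the boundary is independent of $R$.

The map $x\mapsto kx$ takes $(k\Omega,kg_R)$ to $(\Omega,g_{kR})$. This has two consequences.

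- (a) The curvature of $g_R$ is bounded by $c/x$, with $c$ independent of $R$.
- (b) As $R\to\infty$, the manifolds $Z_R$, pointed at points of $C$, converge smoothly to $\mathbb C^2$.

### 4.2. Conical families

Let $E$ be a family of sharp surfaces. Make the choices of Section 4.1 smoothly in $b$, and choose tubular neighborhoods $\nu_b$ of $C_b$. Their complements $W_b$ form a family of 4-manifolds with contact boundary. Identify $Z_R$ with $\nu_b$ by radial diffeomorphisms that vary smoothly with $R$ and are independent of $R$ near the boundary.

The line bundle $\mathcal L(\Omega)$ over $\nu_b$ has degree zero, so it admits a flat unitary connection. Together with the Kähler connection, this defines $A_0$ on $\nu_b$. We take it to be independent of $R$ near the boundary. Locally $\mathcal L(\Omega)$ is spanned by a parallel spinor, which $\mathcal R$ annihilates. Taking the trace of $\mathcal R$, we obtain
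$$\mathcal R=\operatorname{diag}(0,\tfrac12\operatorname{scal})\quad\text{on }Z_R.\tag{4.2}$$

Finally, extend $g_R$, $A_0$ and the closed form $\Omega$ over $W_b$, independently of $R$. We require $[\Omega]$ to lie in $\mathbb R_{\ge0}[\omega]+\mathbb R\,PD[C]$. This is possible: cutting off $x\theta$ in a collar gives $[\Omega]=2\pi R\,PD[C]$. Increasing $R$ by one adds $2\pi PD[C]$ to $[\Omega]$, so $[\Omega]\in\mathcal K$ for large $R$.

We call the resulting data $\mathfrak a_{b,R}$ a *conical family*. Each choice was made from a non-empty contractible space. Hence conical families exist, and they may be prescribed over a finite subset of $B$.

**Lemma 4.1.** *Let $B_0\subset B$ be finite. For each $b\in B_0$, let $\omega_b$ be a symplectic form in the class $[\omega]$ for which $C_b$ is symplectic or Lagrangian, and fix an identification of its canonical $\mathrm{Spin}^c$ structure with $\mathfrak s$. Fix a Taubes datum $\mathfrak a_b^*$ obtained by rescaling $\omega_b$ and a compatible metric.*

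*Then there is a conical family with the following property. For all large $R$ and all $b\in B_0$, the datum $\mathfrak a_{b,R}$ is joined to $\mathfrak a_b^*$ by a path of Taubes data along which $\Omega|_{C_b}\ge0$.*

*Proof.* If $C_b$ is Lagrangian, choose a closed form $\eta$ in the class $PD[C]$ that restricts to an area form on $C_b$. Deforming $\omega_b$ to $\omega_b+\epsilon\eta$ makes $C_b$ symplectic and keeps the class in $\mathcal K$. So we may suppose that $C_b$ is symplectic.

By the symplectic neighborhood theorem, a neighborhood of $C_b$ is symplectomorphic to $\{x_1\le x\le R_1\}$ with the form $d(x\theta)$. Here $2\pi nR_1$ is the area of $C_b$, and $x_1$ is slightly less than $R_1$. Replace this region by $\{x_1\le x\le R\}$ for $R\ge R_1$. We obtain a path of symplectic forms on $X$, with classes in $\mathcal K$, for which $C_b$ is symplectic.

Choose compatible metrics along the path, starting with the given one. For $R\ge3R_1$, take them to equal $g_R$ on this region and to be independent of $R$ outside it. Transport the canonical spinor along the path.

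The left side of (3.4) is bounded over the entire path. For $R\ge3R_1$ this follows from (a), and the remaining part of the path is compact. Multiplying by a large constant $k$ therefore gives a path of Taubes data. Its initial point is joined to $\mathfrak a_b^*$ by rescaling.

For large $R$ the rescaled data have the conical form, with $x_0=kx_1$. We can choose the constants $k$ so that $x_0$ is the same for all $b\in B_0$. Now extend these choices over $B$. ∎

## 5. A non-vanishing result for spinors

**Proposition 5.1.** *Fix a conical family. If $R$ is sufficiently large, then for every $b\in B$ and every solution of (3.1) for $\mathfrak a_{b,R}$, the component $\alpha$ is nowhere zero on $C_b$.*

*Proof.* Below, $c$ denotes constants independent of $b$, $R$ and the solution.

*Step 1: a pointwise bound.* The endomorphisms $\mathcal R$ and $\tau_0$ are uniformly bounded, by (a) and the compactness of $B$. At a maximum of $|\Phi|$, the Weitzenböck formula gives
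$$\tfrac12|\Phi|^4=\langle\tau\Phi,\Phi\rangle\le\langle(\tau_0-\mathcal R)\Phi,\Phi\rangle .$$
Hence $|\Phi|\le c$.

*Step 2: an energy bound.* For a solution, (3.2) becomes
$$\int_X|\nabla_A\Phi|^2+|\tau-\tau_0|^2=-\int_X\langle\mathcal R\Phi,\Phi\rangle .$$
By (a), we can fix $x_*\geq x_0$ so that $|\operatorname{scal}|\le2$ on $\{x\ge x_*\}$. On this region, (4.2) and (3.3) give
$$-\langle\mathcal R\Phi,\Phi\rangle\le|\beta|^2\le\tfrac12|\tau-\tau_0|^2 .$$
For $R>3x_*$, the data on the rest of $X$ are independent of $R$. By Step 1, that part contributes at most $c$ to the right side. Therefore
$$\int_X|\nabla_A\Phi|^2+|\tau-\tau_0|^2\le c.\tag{5.1}$$
Since $\|da\|_{L^2}^2=2\|d^+a\|_{L^2}^2$, we also have $\|da\|_{L^2}\le c$.

*Step 3: a limit on $\mathbb C^2$.* Suppose that the proposition fails. Then there are $R_j\to\infty$, solutions $(A_j,\Phi_j)$, and points $y_j\in C_{b_j}$ with $\alpha_j(y_j)=0$.

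By (b), the geometry around $y_j$ converges to that of $\mathbb C^2$. Steps 1 and 2 allow us to apply local compactness for the Seiberg–Witten equations [KM07, Section 5]. After gauge transformations, a subsequence converges smoothly on compact sets to a solution $(A,\Phi)$ on $\mathbb C^2$ with $\alpha(0)=0$.

The spinor $\Phi$ is bounded, and the same elliptic estimates on unit balls show that $\nabla_A\Phi$ is bounded. By (5.1) and (3.3),
$$\nabla_A\Phi,\quad \beta,\quad 1-|\Phi|^2\quad\text{belong to }L^2(\mathbb C^2).$$

*Step 4: the limit has no zeros.* On $\mathbb C^2$ we have $\mathcal R=0$, and $\nabla_A$ preserves the splitting of $S^+$. The second component of the Weitzenböck formula is
$$\nabla_A^*\nabla_A\beta+\tfrac12(|\Phi|^2+1)\beta=0 .$$
Integration by parts gives $\beta=0$. The equations then say that $F_A^{0,2}=0$ and $\bar\partial_A\alpha=0$. Thus $\alpha$ is a holomorphic section of a holomorphic line bundle.

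The function $1-|\alpha|^2$ is Lipschitz and square integrable, so it tends to zero at infinity. The zero set of $\alpha$ is therefore a non-empty compact complex curve in $\mathbb C^2$. This contradicts the maximum principle. ∎

For fixed $R$, compactness of the moduli space shows that the conclusion persists under sufficiently small perturbations of the equations.

## 6. Proofs of Theorems 1.2–1.4

### 6.1. The relative Chern class

In the situation of Lemma 4.1, let
$$\lambda\in H^2(E,E|_{B_0};\mathbb Z)$$
be the Chern class of $\mathcal L$ relative to the trivializations $t_{\omega_b}$. Take the conical family of that lemma, with $R$ large. Define $m$ and $u$ as in Section 3.3, using a perturbation small enough for Proposition 5.1 to apply.

**Proposition 6.1.** *We have $m\lambda=-u|_E$.*

*Proof.* Let $q:\widetilde E\to E$ be the pullback of $p:\mathcal M\to B$, so that $\widetilde E\subset\mathcal M\times X$. By Proposition 5.1, the components $\alpha$ form a nowhere zero section of $q^*\mathcal L\otimes\mathbb U$ over $\widetilde E$.

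Over $b\in B_0$, use the chosen trivialization of $\mathbb U$. The section is then the projection of $\Phi_0$ to $\mathcal L$. This projection stays nonzero along the path in Lemma 4.1, so it is homotopic to $t_{\omega_b}$. Hence
$$q^*\lambda+c_1(\mathbb U)|_{\widetilde E}=0$$
in relative cohomology. Apply $q_!$. The projection formula gives $q_!q^*\lambda=m\lambda$, and base change gives $q_!(c_1(\mathbb U)|_{\widetilde E})=u|_E$. ∎

*Proof of Theorem 1.2.* Let $B_0$ be the given finite set, which may be empty. Fix one Taubes datum $\mathfrak a^*$ for a multiple of $\omega$. In Lemma 4.1 take $\omega_b=\omega$ and $\mathfrak a_b^*=\mathfrak a^*$ for all $b\in B_0$.

Set $B'=B\times[0,1]$ and $B_0'=(B\times\{0\})\cup(B_0\times[0,1])$. We define a family of data over $B'$ as follows:

- over $B\times\{0\}$ it is constantly $\mathfrak a^*$;
- over $B_0\times[0,1]$ it consists of the paths of Lemma 4.1;
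- over $B\times\{1\}$ it is the conical family.

It extends over $B'$ because the space of data is convex, and it consists of Taubes data over $B_0'$.

Section 3.3 now gives $m=\pm1$. It also shows that $u$ is the restriction of a class in $H^2(B'\times X,B_0'\times X)$. This group is zero, since $B'$ deformation retracts onto $B_0'$. By Proposition 6.1, $\lambda=0$.

Thus $\mathcal L$ has a trivialization that extends the given ones over $B_0$. Substituting it into (2.1) proves the theorem. ∎

### 6.2. Diffeomorphisms of the pair

*Proof of Theorem 1.4.* Let $f$ be the diffeomorphism, and set $\omega_0=\omega$ and $\omega_1=f^*\omega$. These forms are cohomologous, and $C$ is symplectic for both.

Cohomologous symplectic forms on a closed 4-manifold have isomorphic canonical $\mathrm{Spin}^c$ structures. This is a consequence of Taubes's work [Ta94, Ta95]; see [Sl13, Corollary A]. (For $\mathbb{CP}^2$ it is immediate here, since $f$ acts trivially on cohomology.) Fix such an isomorphism.

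Apply Proposition 6.1 to the constant family $E=[0,1]\times C$, with $B_0=\{0,1\}$. We have $m=\pm1$, and
$$u\in H^2([0,1]\times X,\{0,1\}\times X;\mathbb Z)\cong H^1(X;\mathbb Z)=0 .$$
Thus $\lambda=0$, which means that $t_{\omega_0}$ and $t_{\omega_1}$ are homotopic. The two adjunction isomorphisms therefore agree up to homotopy. By Section 2.2,
$$\phi_r(\omega,C)=\phi_r(f^*\omega,C)=(f|_C)^*\phi_r(\omega,C).\qquad∎$$

We use the following description of the algebraic monodromy.

**Theorem 6.2** ([Sa19, Theorems A and B], completed for odd $d$ by [CS21]). *For a smooth plane curve of degree $d\ge5$, the group $\operatorname{Mon}(C)$ is the stabilizer of $\phi_d$. A non-separating simple closed curve is a vanishing cycle if and only if its $\phi_d$-winding number vanishes in $\mathbb Z/(d-3)$.*

*Proof of Theorem 1.3.* A diffeomorphism of $\mathbb{CP}^2$ that preserves the oriented surface $C$ fixes $[C]$, and hence the class of the Fubini–Study form. Theorem 1.4 gives
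$$\operatorname{Ext}(\mathbb{CP}^2,C)\subset\operatorname{Stab}(\phi_d).$$
The result follows from (1.1) and Theorem 6.2. ∎

*Proof of Corollary 1.6.* The twist about a vanishing cycle lies in $\operatorname{Mon}(C)$, so it extends.

Conversely, suppose that the twist $T_\gamma$ extends. Then it preserves $\phi_d$. Choose a simple closed curve $\delta$ meeting $\gamma$ once. Winding numbers satisfy
$$\phi_d(T_\gamma\delta)=\phi_d(\delta)\pm\phi_d(\gamma),$$
so $\phi_d(\gamma)=0$. By Theorem 6.2, $\gamma$ is a vanishing cycle. ∎

## 7. Surface bundles and Lagrangian surfaces

### 7.1. Characteristic classes

*Proof of Theorem 1.7.* Use rational coefficients, and write $c=PD[C]$ and $c_1=c_1(X)$. Since $b_1(X)=0$, the class dual to $E$ in $B\times X$ is $c+y$ for some $y\in H^2(B)$. By Theorem 1.2,
$$e(N)=(c+y)|_E,\qquad e(T)=(c_1-c-y)|_E .$$

For $z\in H^*(B\times X)$ we have $\pi_!(z|_E)=\int_Xz\,(c+y)$. Applying this to the identity $e(TX)|_E=e(T)e(N)$ gives
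$$\chi(X)\,y=\int_X(c_1-c-y)(c+y)^2=(2c_1\cdot c-3c\cdot c)\,y .$$
If the fibers have genus $g$, then sharpness turns this into
$$\bigl(\chi(X)+c\cdot c+4g-4\bigr)\,y=0 .$$
The coefficient is positive, so $y=0$.

It follows that $\kappa_i=\int_X(c_1-c)^{i+1}c$, which vanishes for $i\ge1$ by degree. When $B$ is a closed oriented surface, the signature of $E$ is $\frac13\langle\kappa_1,[B]\rangle$. ∎

### 7.2. Maslov classes

*Proof of Theorem 1.8.* Let $C_t$ be the isotopy, with $C_0$ and $C_1$ Lagrangian, and orient it. Let $\Sigma$ be the annulus swept out by a loop in $C_0$. We must show that its Maslov index $\mu(\Sigma)$ is zero.

Fix a compatible almost complex structure $J$. Let $e_1,e_2$ be an oriented orthonormal basis of a Lagrangian tangent plane. The vectors
$$e_1\wedge e_2\in K^{-1},\qquad e_1\otimes Je_1\in T\otimes N$$
are independent of the basis. For the second, this is because $J:T\to N$ reverses orientation.

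The adjunction isomorphism is natural under $U(2)$, which acts transitively on oriented Lagrangian planes. It therefore matches these two vectors up to a universal constant. Theorem 1.2 gives an equality of relative Chern numbers
$$\tfrac12\mu(\Sigma)=\langle c_1(K^{-1},e_1\wedge e_2),\Sigma\rangle=\langle c_1(T\otimes N,e_1\otimes Je_1),\Sigma\rangle .$$

The surfaces are also sharp with the opposite orientation. Reversing the orientation leaves $\mu(\Sigma)$ unchanged. It conjugates both $T$ and $N$, so it changes the sign of the right side. Hence $\mu(\Sigma)=0$. ∎

Our argument needs positive self-intersection to produce the cone, and it is specific to the smooth category. It leaves the following open.

**Question 7.1.** Which parts of Theorem 1.2 hold for symplectic surfaces with $C\cdot C\le0$? Does every mapping class of a plane curve of even degree extend to a homeomorphism of $\mathbb{CP}^2$?

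## Appendix A. Taubes's lemma with a uniform constant

*Proof of Lemma 3.2.* Put $\psi=\nabla_{A_0}\Phi_0$. Since $\Omega$ is closed and $D_{A_0}\Phi_0=0$, the spinor-valued 1-form $\psi$ is pointwise orthogonal to $\Phi_0$ [Ta94]. The Weitzenböck formula gives $\mathcal R\Phi_0=-\nabla_{A_0}^*\psi$.

Write $\Phi=\alpha\Phi_0+\beta$ and $d_a=d+a$, and consider the Hermitian form
$$Q(\Psi,\Psi')=\int_X\langle\nabla_A\Psi,\nabla_A\Psi'\rangle+\langle\mathcal R\Psi,\Psi'\rangle .$$
Integration by parts gives
$$Q(\alpha\Phi_0,\Psi)=\int_X\langle d_a\alpha\otimes\Phi_0,\nabla_A\Psi\rangle-\langle\psi,\overline{d_a\alpha}\otimes\Psi\rangle .$$
Taking $\Psi=\alpha\Phi_0$, we find $Q(\alpha\Phi_0,\alpha\Phi_0)=\int|d_a\alpha|^2$. Taking $\Psi=\beta$ and using $\langle\Phi_0,\nabla_A\beta\rangle=-\langle\psi,\beta\rangle$, we find
$$|Q(\alpha\Phi_0,\beta)|\le2\int_X|\psi|\,|d_a\alpha|\,|\beta| .$$
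Also $Q(\beta,\beta)\ge-\int|\mathcal R||\beta|^2$. Therefore
$$Q(\Phi,\Phi)\ge\int_X\tfrac12|d_a\alpha|^2-(8|\psi|^2+|\mathcal R|)|\beta|^2 .$$

Combining this with (3.2)–(3.4), we obtain, for every pair $(a,\Phi)$,
$$\int_X|D_A\Phi|^2+\tfrac12|P-\tau+\tau_0|^2\ \ge\ \int_X\tfrac12|d_a\alpha|^2+\tfrac14(1-|\Phi|^2)^2+\tfrac12|\beta|^2 .\tag{A.1}$$
A solution thus has $\beta=0$, $|\alpha|=1$ and $d_a\alpha=0$. It is gauge equivalent to $(A_0,\Phi_0)$.

For regularity, let $(\dot a,\dot\Phi)$ solve the linearized equations, and apply (A.1) to $(t\dot a,\Phi_0+t\dot\Phi)$. The left side is $O(t^4)$. The coefficient of $t^2$ on the right must vanish, so
$$\dot\beta=0,\qquad \operatorname{Re}\dot\alpha=0,\qquad \dot a=-d\dot\alpha .$$
Hence $(\dot a,\dot\Phi)$ is an infinitesimal gauge transformation. The solution is irreducible and the index is zero, so the linearization is surjective. ∎
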